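\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{intromain}{Theorem~\ref{thm:main}}
\newtheorem*{introcor}{Corollary~\ref{cor:FP}}
\newtheorem*{introsharp}{Theorem~\ref{thm:sharp}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\FV}{FV}

\title{Higher Dehn Functions of Metabelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F16, 20J05, 14T90}

\begin{document}

\begin{abstract}
We determine how fast the higher-dimensional isoperimetric functions of a tame
metabelian group can grow. If the tropical variety attached to the group is
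$(k+1)$-tame, then every $k$-cycle of volume $N$ has a filling of volume at most
$\exp(CN^{1/k})$. This rate is attained for every $k$. For groups with torsion
commutator subgroup, the filling functions are polynomially bounded in all
dimensions in which they are defined. No assumption is made on the rank or on
the Krull dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated metabelian group, written as an extension
\[ 1\to A\to G\to Q\to 1 \]
with $A$ and $Q$ abelian. Then $A$ is a finitely generated $\Z Q$-module. Bieri
and Strebel \cite{BS} attached to it a closed subset $\Sigma$ of the unit sphere
of $Q\otimes\R$. By \cite{BG84}, this is the set of directions in the
tropicalization of the support of $A$, taken over all valuations which are
non-negative on $\Z$. The module is \emph{$m$-tame} if any $m$ points of
$\Sigma$ lie in an open hemisphere. The group $G$ is finitely presented exactly
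when $A$ is $2$-tame \cite{BS}, and Bieri and Groves \cite{BG82} conjectured
that type $FP_m$ is likewise equivalent to $m$-tameness.

Finiteness properties are quantified by isoperimetric functions. For a group of
type $FP_{k+1}$, the filling function $\FV_G^{k+1}(N)$ is the volume needed to
fill a $k$-cycle of volume $N$. For a group of type $F_{k+1}$, the Dehn function
$\delta_G^k$ is defined in the same way with spheres and balls. How fast can
these functions grow when $G$ is metabelian?

The case $k=1$ has received much attention. Cornulier and Tessera \cite{CT}
found metabelian groups with quadratic Dehn function, while Kassabov and Riley
\cite{KR} showed that Baumslag's group has exponential Dehn function. Wang
\cite{Wa} proved a general bound of the form $\exp(N^{2n})$, where $n$ is the
rank of $Q$, and raised the question of an exponential bound. For $k\geq2$, the
estimates known to us concern groups acting on Lie groups or buildings; see
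\cite{Gr93,Yo,LY}. Such an action is built from finitely many absolute values.
When $A$ has Krull dimension at least two, $\Sigma$ is typically infinite, and
we know of no earlier general upper bound.

In this paper we find the optimal bound for tame groups in every dimension.

\begin{intromain}
Let $m\geq2$ and suppose that $A$ is $m$-tame. Then $G$ is of type $F_m$, and
\[ \FV_G^{k+1}(N)\preccurlyeq\exp(N^{1/k})\qquad(1\leq k<m). \]
If $A$ is a torsion group, then these functions are polynomially bounded. The
same bounds hold for $\delta^k_G$ when $2\leq k<m$.
\end{intromain}

Thus exponential growth never occurs for cycles of dimension $k\geq2$. The
exponent $1/k$ cannot be lowered.

\begin{introsharp}
For every $k\geq1$ there is a polycyclic metabelian group $G$ with
$\FV_G^{k+1}(N)\simeq\exp(N^{1/k})$.
\end{introsharp}

The assertion of type $F_m$ in Theorem~\ref{thm:main} is needed for the
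functions to be defined. It is one implication of the conjecture of Bieri and
Groves, of which cases were proved in \cite{Ab,Ko,BH}, and here it comes out of
the filling estimate. We do not prove the converse implication. Where the
converse is available in the literature, tameness can be removed from the
statement.

\begin{introcor}
Let $k\geq1$ and let $G$ be a metabelian group of type $FP_{k+1}$.
\begin{enumerate}
\item If $G=A\rtimes Q$, or if $G$ has finite Pr\"ufer rank, then
$\FV_G^{k+1}(N)\preccurlyeq\exp(N^{1/k})$.
\item If the commutator subgroup of $G$ is torsion, then $\FV_G^{k+1}$ is
polynomially bounded.
\end{enumerate}
\end{introcor}

Here is an outline of the argument. After preliminaries in
\S\ref{sec:prelim}, we construct in \S\ref{sec:labels} a free $G$-complex whose
simplices carry labels in free $\Z Q$-modules. Each simplex has a support in
$Q$, and hence a radius. Our goal is to reduce the radius by a definite
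\emph{factor}, while multiplying the number of simplices by a constant. In
directions outside $\Sigma$, labels can be pushed towards the center; this idea
is due to Bieri--Strebel \cite{BS} and Bieri--Renz \cite{BR}. In
\S\ref{sec:compression} we show that a chain of dimension at most $m$ can be
deformed, at bounded cost, so that each simplex involves essentially only $m$ of
the remaining directions. Tameness then provides a smaller ball around the
support. The two deformations are combined in \S\ref{sec:shrinking}.

In \S\ref{sec:filling} we show that a $k$-cycle of volume $N$ bounds a chain of
$O(N)$ simplices of radius $O(N^{1/k})$. This is an analogue of Gromov's filling
radius inequality \cite{Gr83}, proved by averaging in the manner of Federer and
Fleming. Shrinking these simplices gives Theorem~\ref{thm:main}. Examples are
treated in \S\ref{sec:examples}.

\section{Filling functions and tame modules}\label{sec:prelim}

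\subsection{General notation}
Chains have integer coefficients. The \emph{mass} $|w|$ of a chain is the sum of
the absolute values of its coefficients. For a semi-simplicial set $D$, the
group $C_k(D)$ is free on all $k$-simplices. Simplicial sets are regarded as
semi-simplicial sets for this purpose, except that $C_*(\Delta^k)$ has the faces
of $\Delta^k$ as a basis.

We write $f\preccurlyeq g$ if $f(N)\leq Cg(CN+C)+CN+C$ for some $C$, and
$f\simeq g$ if also $g\preccurlyeq f$. The letter $C$ denotes constants which
may change from line to line. They depend on $G$, on $m$ and on choices which
have been fixed.

\subsection{Filling functions}
Choose a free $\Z G$-resolution of $\Z$ with finite bases in degrees $\leq k+1$.
Then $\FV_G^{k+1}(N)$ is the least number such that every $k$-cycle of mass at
most $N$ bounds a chain of at most that mass. Up to $\simeq$, it does not depend
on the resolution and is unchanged on passing to a subgroup of finite index. For
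groups of type $F_{k+1}$ and $k\geq2$ one has
$\delta_G^k\preccurlyeq\FV_G^{k+1}$; see \cite{ABDY}.

Fix a left invariant word metric on $G$. Let $EG$ be the semi-simplicial set of
all tuples $(g_0,\dots,g_k)$, and let $R_d\subset EG$ consist of the tuples of
diameter at most $d$. For two maps $f,f'$ from a set of vertices to $G$, the
\emph{prism}
\[ (g_0,\dots,g_k)\mapsto\sum_i(-1)^i(fg_0,\dots,fg_i,f'g_i,\dots,f'g_k) \]
is a chain homotopy from $f$ to $f'$.

\begin{lem}\label{lem:rips}
Let $f_1,\dots,f_{m-1}$ be increasing functions. Suppose that for every $d$
there are $d'$ and $C$ such that, for $1\leq k<m$, each $k$-cycle of $R_d$ of
mass at most $N$ bounds a chain of $R_{d'}$ of mass at most $Cf_k(CN)$. Then $G$
is of type $FP_m$ and $\FV_G^{k+1}\preccurlyeq f_k$ for $1\leq k<m$.
\end{lem}

\begin{proof}
The complexes $R_d$ have $G$-finite skeleta, are connected for $d\geq1$, and
exhaust the contractible free $G$-complex $EG$. By hypothesis, the reduced
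homology of $R_d$ in degrees $<m$ dies in $R_{d'}$. Brown's criterion
\cite[Theorem~2.2]{Br} gives type $FP_m$.

Take a free resolution with finite bases in degrees $\leq m$, together with
equivariant chain homotopy equivalences to and from $C_*(EG)$. In degrees
$\leq m$, the first lands in some $C_*(R_d)$ and multiplies mass by a bounded
factor. The second is bounded on $C_*(R_{d'})$, and their composition is
homotopic to the identity by a bounded homotopy. This transfers the estimate.
\end{proof}

\subsection{Tameness}
Choose an inner product on $Q\otimes\R$.

\begin{defn}
A unit vector $u$ is \emph{contracting} if there is $\lambda\in\Z Q$ which acts
as the identity on $A$ and satisfies $\langle u,y\rangle<0$ for all
$y\in\supp\lambda$. We let $\Sigma$ be the set of unit vectors which are not
contracting. The module $A$ is \emph{$m$-tame} if every subset of $\Sigma$ with
at most $m$ elements lies in an open hemisphere.
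\end{defn}

The set $\Sigma$ is closed. By \cite[Proposition~2.1]{BS}, the vector $u$ is
contracting if and only if $A$ is finitely generated over the monoid ring of
$\{q\mid\langle u,q\rangle\leq0\}$. So $\Sigma$ is the usual set $\Sigma_A^c$ up
to a sign, which does not affect tameness. This description also shows that
$\Sigma$ is unchanged if $Q$ is replaced by a complement of its torsion
subgroup. We therefore assume that $Q=\Z^n\subset\R^n$. If $n=0$, then $G$ is
abelian and its filling functions are polynomially bounded, so we assume
$n\geq1$.

We write $\bar g\in Q$ for the image of $g\in G$, and $[q]\in\Z Q$ for the
element given by $q\in Q$.

\subsection{Euclidean balls}
The closed ball in $\R^n$ with center $x$ and radius $r$ is denoted $B(x,r)$. A
nonempty finite set $S$ lies in a unique smallest ball. We call its radius
$\rad S$ and its center $c(S)$.

\begin{lem}\label{lem:balls}
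Let $S\subset B(0,t)$ and $\rad S\leq r\leq t$. Then $S\subset B(x,r)$ for some
$x$ with $|x|^2\leq t^2-r^2$. In particular, $|c(S)|^2\leq t^2-(\rad S)^2$.
\end{lem}

\begin{proof}
Let $S\subset B(z,r)$. We may assume that $\theta=(t^2-r^2)/|z|^2$ is defined
and less than $1$, since otherwise $x=z$ works. For $y\in S$ we have
\[ |y-\theta z|^2=(1-\theta)|y|^2+\theta|y-z|^2-\theta(1-\theta)|z|^2\leq r^2, \]
and $|\theta z|^2=\theta(t^2-r^2)$. For the last assertion take $r=\rad S$.
\end{proof}

\section{Labelled simplices}\label{sec:labels}

This section translates fillings in $G$ into linear algebra over $\Z Q$.

\subsection{Linearizing the extension}
Let $I_G$ denote the augmentation ideal, put $M=I_G/I_AI_G$, and let
$\xi(g)\in M$ be the class of $g-1$. Then $\xi(gh)=\xi(g)+\bar g\,\xi(h)$, and
there is an exact sequence of $\Z Q$-modules
\[ 0\to A\xrightarrow{\ \xi\ }M\xrightarrow{\ \partial\ }I_Q\to0,
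\qquad\partial\xi(g)=[\bar g]-[0]; \]
see \cite[\S VI.6]{HS}. As in the Magnus embedding, $G$ acts on $M$ by
$g\cdot\mu=\xi(g)+\bar g\mu$. The element $z(\mu)=[0]+\partial\mu$ of $\Z Q$ has
augmentation one and satisfies $z(g\cdot\mu)=\bar g\,z(\mu)$. The subgroup $A$
acts simply transitively on each fiber of $z$. It follows that $G$ acts freely.

Let $E$ be the cellular chain complex of the unit cubulation of $\R^n$. Its
part in positive degrees resolves $I_Q$. Since $\Z Q$ is Noetherian, there is a
resolution $\cdots\to F_2\to F_1\to A\to0$ by finitely generated free
$\Z Q$-modules. We regard $F$ as a complex with $F_0=0$. The horseshoe lemma
gives a resolution $\cdots\to P_2\to P_1\to M\to0$ with $P_j=E_j\oplus F_j$. Put
$P_0=\Z Q$ and use the composition $P_1\to M\to\Z Q$ as the last differential.
Then $F$ is a subcomplex of $P$, and $P/F=E$.

\subsection{Supports}
Choose $\Z Q$-bases of the $F_j$, and use the cubes with lowest vertex $0$ as
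bases of the $E_j$. Their translates form a $\Z$-basis of $P$, whose members we
call \emph{cells}. Let $\|\cdot\|$ be the corresponding $\ell^1$-norm.

We define supports by induction on the degree. For a member $e$ of the
$\Z Q$-basis put $\supp e=\{0\}\cup\supp\partial e$. Extend this to all cells by
translation, and let the support of an element of $P$ be the union of the
supports of its cells. Then $\partial$ does not enlarge supports, and the cells
of any fixed degree have nonempty supports of bounded diameter. For
$S\subset\R^n$, let $F(S)$ be the subcomplex spanned by the cells of $F$ which
are supported in $S$ and have degree at most $m+1$.

\begin{lem}\label{lem:division}
Let $1\leq j\leq m$, $s\geq1$ and $q\in Q$. If $p\in\partial P_{j+1}$ is
supported in $B(q,s)$, then $p=\partial p'$ with $p'$ supported in $B(q,Cs)$ and
$\|p'\|\leq\exp(Cs)\|p\|$.
\end{lem}

\begin{proof}
We use Gr\"obner division with a weighted norm. Assume $q=0$. Write $\Z Q$ as a
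quotient of $S=\Z[x_1,\dots,x_{2n}]$ by sending the variables to the generators
and their inverses. Then $P_j$ is a quotient of some $S^c$. Let $W\subset S^c$
be the preimage of $\partial P_{j+1}$. Lift $p$ to $f\in W$ of degree $O(s)$ and
with the same norm.

Give the variables and the basis vectors rationally independent weights in
$[1,2]$, and order the monomials $y$ of $S^c$ by their total weight $\omega(y)$.
Choose $f_1,\dots,f_t\in W$ whose leading terms generate the module of leading
terms of $W$. For each subset of their leading coefficients, fix a B\'ezout
relation for the greatest common divisor. The leading term $\alpha y$ of any
element of $W$ can then be cancelled by subtracting $\sum b_iy_if_i$, where
$|b_i|\leq C|\alpha|$ and each $y_if_i$ that occurs has leading monomial $y$.

The terms created have total norm at most $C|\alpha|$ and weight at most
$\omega(y)-\epsilon$, for a fixed $\epsilon>0$. Hence, for a large fixed $T$,
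this step lowers the weighted norm $\sum_y|\alpha_y|T^{\omega(y)}$ by at least
$|\alpha|T^{\omega(y)}/2$. Starting from $f$, the process terminates, and the
numbers $|\alpha|$ which occur add up to at most $\exp(Cs)\|p\|$. All monomials
$y_i$ have degree $O(s)$. Finally, the image of each $f_i$ in $P_j$ is the
boundary of a fixed element of $P_{j+1}$.
\end{proof}

\subsection{The complex $X$}
For a chain complex $U$ in non-negative degrees, let $K(U)$ be its Dold--Kan
simplicial abelian group \cite[\S8.4]{We}. A $k$-simplex is a chain map
$C_*(\Delta^k)\to U$. Its values on the faces of $\Delta^k$ will be called its
\emph{labels}. The functor $K$ is exact, and a map from a semi-simplicial set
$D$ to $K(U)$ is the same as a chain map $C_*(D)\to U$.

\begin{defn}
We put $X=K(\cdots\to P_2\to P_1\to M)$, with $M$ in degree zero. The
\emph{shadow} of a simplex $\sigma$ of $X$ is the simplex of $K(P)$ obtained by
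replacing each vertex label $\mu$ by $z(\mu)$. The \emph{support} of $\sigma$ is
the union of the supports of the labels of its shadow. The \emph{size}
$\|\sigma\|\geq1$ is the largest norm of these labels.
\end{defn}

We write $\rad\sigma$ and $c(\sigma)$ for the radius and center of the support.
The simplices of radius at most $r$ form a subcomplex $X_r$.

The group $G$ acts freely on $X$, by the affine action on vertex labels and
through $Q$ on the other labels. Radius and size are invariant. The shadow map
is a covering with group $A$ onto the subcomplex of $K(P)$ where all vertex
labels have augmentation one.

The complex defining $X$ is exact, so compatible labels on the boundary of a
simplex always extend. Hence there is an equivariant semi-simplicial map
\[ \iota\colon EG\to X \]
which sends the vertex $g$ to $\xi(g)$. We fix one. On each $R_d$, in
dimensions $\leq m$, its values have bounded radius and size.

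\section{Compression of chains}\label{sec:compression}

The $m$-skeleton of a product of circles is covered by the products of $m$ of
the factors. We need a twisted and uniform version of this fact.

\subsection{A connectivity statement}
Let $T$ be a finite partially ordered set. Let $U$ be a chain complex of abelian
groups with $U_0=0$, together with a decomposition $U=\bigoplus_{t\in T}U^t$ of
graded groups such that $\partial U^t\subset\bigoplus_{s\leq t}U^s$. Every lower
set $S\subset T$ gives a subcomplex $U^S=\bigoplus_{t\in S}U^t$.

\begin{lem}\label{lem:connected}
Let $m\geq0$, and let $\mathcal S$ be a family of lower sets such that every
subset of $T$ with at most $m$ elements is contained in a member of
$\mathcal S$. Put $Y=\bigcup_{S\in\mathcal S}K(U^S)$. Then the pair $(K(U),Y)$
is $m$-connected.
\end{lem}

\begin{proof}
We use induction on $|T|$, for all $m$ at once. The claim is clear if $T$ is
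empty. It is also clear if $m=0$, because $K(U)$ has a single vertex. Otherwise
choose a maximal element $t$, and put $T'=T\setminus\{t\}$, $K'=K(U^{T'})$ and
\[ Y'=\bigcup_{S\in\mathcal S}K(U^{S\setminus\{t\}}),\qquad
Y''=\bigcup_{t\in S\in\mathcal S}K(U^{S\setminus\{t\}}). \]
By induction, $(K',Y')$ is $m$-connected and $(K',Y'')$ is $(m-1)$-connected.

Consider the projection $\pi\colon K(U)\to K(U/U^{T'})$. Let $Z_j$ be the union
of $Y$ and the preimage of the $j$-skeleton. The base has one vertex, so $Z_0$
is obtained from $Y$ by attaching $K'$ along $Y'$.

Let $x$ be a nondegenerate $j$-simplex of the base, with $j\geq1$. By exactness
it lifts to a simplex $\tilde x$ of $K(\bigoplus_{s\leq t}U^s)$. Translation by
$\tilde x$ identifies the pullback of $\pi$ along $x$ with $\Delta^j\times K'$.
For $t\in S$, it identifies the part lying in $K(U^S)$ with
$\Delta^j\times K(U^{S\setminus\{t\}})$. For $t\notin S$, the complex $K(U^S)$
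lies over the vertex. Thus $Z_j$ is obtained from $Z_{j-1}$ by attaching copies
of $\Delta^j\times K'$ along
\[ \partial\Delta^j\times K'\ \cup\ \Delta^j\times Y''. \]
This pair is $(m-1+j)$-connected, hence $m$-connected. The claim follows, since
the $Z_j$ exhaust $K(U)$.
\end{proof}

\subsection{Uniform bounds}
For a subcomplex $U\subset F$, let $X(U)\subset X$ consist of the simplices
whose shadow has all vertex labels equal to $[0]$ and all other labels in $U$.
This is a covering of $K(U)$ with group $A$.

\begin{prop}\label{prop:compression}
For all $b,J\geq1$ there is $b'$ with the following property. Let
$U(1),\dots,U(J)\subset U\subset F$ be subcomplexes spanned by cells, such that
any set of at most $m$ cells of $U$ lies in one $U(j)$. Put
$Y=\bigcup_jX(U(j))$. Let $w$ be a $k$-chain of $X(U)$, with $k\leq m$ and
$|w|\leq b$, whose simplices have size at most $\ell$ and whose boundary lies in
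$Y$. Then
\[ w=w'+\partial u, \]
where $w'$ is a chain of $Y$ and $u$ is a chain of $X(U)$, both of mass at most
$b'$ and with simplices of size at most $b'\ell$.
\end{prop}

\begin{proof}
Suppose not. For each $i\geq1$ choose a counterexample
$(U_i,U_i(j),w_i,\ell_i)$ for $b'=i$. The \emph{type} of a cell $e$ of $U_i$ is
the set $\{j\mid e\in U_i(j)\}$. There are finitely many possibilities for the
combinatorial data. After passing to a subsequence we may therefore assume:
\begin{enumerate}
\item the set $T$ of types which occur is independent of $i$;
\item $w_i$ is the image of a fixed chain $w$ of a fixed finite semi-simplicial
set $D$ under an embedding $D\to X(U_i)$, whose values have size at most
$\ell_i$;
\item each simplex of $\partial w$ is mapped to $X(U_i(j))$ for an index $j$
independent of $i$.
\end{enumerate}

Let $\mathbf U$ be the complex whose elements of a given degree are the
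sequences $(p_i)$, with $p_i\in U_i$ of that degree and $\|p_i\|=O(\ell_i)$. It
is the direct sum of its parts of type $t\in T$. Order $T$ by reverse inclusion.
The differential is compatible with this order, the sets
$S_j=\{t\mid j\in t\}$ are lower sets, and any $m$ types lie in a common $S_j$.
By Lemma~\ref{lem:connected}, the pair
$(K(\mathbf U),\bigcup_jK(\mathbf U^{S_j}))$ is $m$-connected.

Pull back the covering $\prod_iX(U_i)\to\prod_iK(U_i)$ to this pair. The
resulting pair $(\mathbf X,\mathbf Y)$ has no homology in degrees $\leq m$. The
embeddings in (2) define a map $D\to\mathbf X$, which turns $w$ into a relative
cycle by (3). Hence $w=w'+\partial u$ in $\mathbf X$, with $w'$ in $\mathbf Y$.
Projecting to the $i$-th factor gives a decomposition of $w_i$ with masses
$O(1)$ and sizes $O(\ell_i)$. For large $i$ this is a contradiction.
\end{proof}

\section{Shrinking the support}\label{sec:shrinking}

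From now on $A$ is $m$-tame. By compactness of $\Sigma^m$, there are $a>0$ and a
finite nonempty set $V$ of unit vectors such that for all
$u_1,\dots,u_m\in\Sigma$ some $v\in V$ satisfies $\langle u_i,v\rangle>3a$ for
every $i$. Let $\Sigma_a$ be the set of unit vectors at distance less than $a$
from $\Sigma$. For $0<\beta<1$ and $r>0$ put $R=2\sqrt\beta\,r$ and
\[ \Omega=B(0,r-R)\cup
\{y\neq0\mid |y|\leq(1+2\beta)r,\ y/|y|\in\Sigma_a\}. \]
In \S\S\ref{ss:push}--\ref{ss:local} we assume that $\beta$ is sufficiently
small, and that $r$ is sufficiently large in terms of $\beta$.

\subsection{Pushing in contracting directions}\label{ss:push}

\begin{lem}\label{lem:common}
Any set of at most $m$ cells of $F(\Omega)$ is supported in $B(Rv,r)$ for some
$v\in V$.
\end{lem}

\begin{proof}
Cells supported in $B(0,r-R)$ impose no condition. For any other cell $e$ there
is $u\in\Sigma$ such that each $y\in\supp e$ has $|y|\geq r/2$ and direction
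within $2a$ of $u$. Choose $v$ for these vectors $u$. Then
$\langle y,v\rangle\geq a|y|$, so
\[ |y-Rv|\leq|y|-aR+\frac{R^2}{2|y|}\leq(1+6\beta-2a\sqrt\beta)\,r\leq r.
\qedhere \]
\end{proof}

\begin{prop}\label{prop:push}
There is a constant $L$, independent of $\beta$ and $r$, and an additive map
$H\colon P\to P$ of degree one with the following properties. Put
$\Phi=1-\partial H-H\partial$, and let $e$ be a cell of degree at most $m$
supported in $B(0,(1+\beta)r)$.
\begin{enumerate}
\item $\Phi e\in\Z[0]\oplus F(\Omega)$.
\item If $|x|\leq R$, $t\geq r$ and $\supp e\subset B(x,t)$, then $He$ and
$\Phi e$ are supported in $B(x,t+L)$.
\item $\|He\|$ and $\|\Phi e\|$ are at most $\exp(Cr)$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct maps $H_0,\dots,H_J$, with $J$ independent of $\beta$ and $r$. We
put $\Phi_i=1-\partial H_i-H_i\partial$ and
$H=\sum_iH_i\Phi_{i-1}\cdots\Phi_0$, so that $\Phi=\Phi_J\cdots\Phi_0$. Let
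$\rho_x(p)$ denote the largest distance from $x$ to a point of $\supp p$.

The first map contracts $E$. Let $j_0=\lceil2r\rceil$. For $0\leq j\leq j_0$,
the monotone $1$-Lipschitz map $y\mapsto\lfloor jy/j_0\rfloor$ of $\Z$ induces a
chain map of the cell complex of $\R$. Consecutive maps are homotopic, by
sending a vertex to the path between its two images. For $|y|\leq2r$ this path
has length at most one. Take $n$-th tensor powers and add the homotopies over
$j$. This gives a homotopy on $E$ between the identity and the projection to
$\Z[0]$. It sends a cube $e\subset B(0,2r)$ to a sum of $O(r)$ cubes, each at
bounded distance from a segment joining $0$ to a point of $e$. Extend it by zero
on $F$ to obtain $H_0$. Then $\Phi_0$ takes values in $\Z[0]\oplus F$, and
\begin{equation}\label{eq:H0}
\rho_x(H_0e),\ \rho_x(\Phi_0e)\leq\max\{\rho_x(e),|x|\}+C.
\end{equation}

The remaining maps are defined on $\Z[0]\oplus F$ and vanish on $\Z[0]$. The
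complement of $\Sigma_a$ in the sphere is compact and consists of contracting
vectors. So there are $\epsilon,c>0$, unit vectors $u_1,\dots,u_J$, and elements
$\lambda_1,\dots,\lambda_J\in\Z Q$ acting as the identity on $A$, such that each
unit vector outside $\Sigma_a$ is within $\epsilon$ of some $u_i$, and
\begin{equation}\label{eq:inward}
\langle u,y\rangle\leq-c\qquad\text{for }|u-u_i|\leq4\epsilon,\ y\in\supp\lambda_i.
\end{equation}
Since $F$ is a free resolution of $A$, there are $\Z Q$-linear maps $h_i$ with
$\partial h_i+h_i\partial=1-\lambda_i$ on $F$.

Let $W_i$ be the set of points of norm at least $r/2$ whose direction is within
$3\epsilon$ of $u_i$. Let $\chi_i$ be the projection of $F$ which fixes the
cells whose support meets $W_i$ and kills the others. Put
$\nu=\lceil3R/c\rceil$ and
\[ H_i=h_i(1+\lambda_i+\dots+\lambda_i^{\nu-1})\chi_i. \]
In degrees $\leq m$, the maps $H_i$ and $\Phi_i$ have norm at most $\exp(Cr)$
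and move supports by $O(R)$. This proves (3).

Suppose that $\chi_ie=e$ and $|x|\leq R$. As $R/r$ is small, every point $y$
within $O(R)$ of $\supp e$ has the property that the direction of $y-x$ is
within $4\epsilon$ of $u_i$. By \eqref{eq:inward}, each of $j\leq\nu$ successive
translations by points of $\supp\lambda_i$ lowers the distance to $x$ by at
least $c$. Thus
\begin{equation}\label{eq:descent}
\rho_x(\lambda_i^je)\leq\rho_x(e)-cj\qquad(0\leq j\leq\nu).
\end{equation}
The map $h_i$ moves supports by a bounded amount, and $\partial$ does not
enlarge them. Hence, for every cell $e$ of $F$ of degree at most $m$,
\begin{equation}\label{eq:lag}
\rho_x(H_ie),\ \rho_x(\Phi_ie)\leq\rho_x(e)+C.
\end{equation}
Let $L$ be the sum of the constants in \eqref{eq:H0} and in the $J$ inequalities
\eqref{eq:lag}. This proves (2).

For (1), let $e_J$ be a cell of $F$ occurring in $\Phi e$. Choose cells $e_i$
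such that $e_0$ occurs in $\Phi_0e$ and $e_i$ occurs in $\Phi_ie_{i-1}$. Suppose
that $y\in\supp e_J$ is not in $\Omega$. We have
$|y|\leq(1+\beta)r+L\leq(1+2\beta)r$. So $|y|>r-R$, and the direction of $y$ is
within $\epsilon$ of some $u_i$. The support of $e_{i-1}$ is within $O(R)$ of
$y$, and is therefore contained in $W_i$. Then $\chi_i$ fixes both $e_{i-1}$ and
its boundary, which gives $\Phi_ie_{i-1}=\lambda_i^\nu e_{i-1}$. Now
\eqref{eq:descent} and \eqref{eq:lag} yield
$|y|\leq(1+\beta)r+L-3R\leq r-R$, a contradiction.
\end{proof}

\subsection{The local deformation}\label{ss:local}

\begin{prop}\label{prop:local}
For every $b$ there is $b'$, independent of $r$, with the following property.
Let $w$ be a $k$-chain of $X$, with $k\leq m$ and $|w|\leq b$. Suppose that its
simplices are supported in $B(0,(1+\beta)r)$ and have size at most $\ell$, and
that $\partial w$ lies in $X_r$. Then $w=w'+\partial u$ with $w'$ in $X_{r+L}$.
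The chains $w'$ and $u$ have mass at most $b'$, and their simplices are
supported in $B(0,(1+2\beta)r)$ and have size at most $b'\exp(Cr)\ell$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:balls}, each simplex $\tau$ of $\partial w$ is supported in a
ball $B(x_\tau,r)$ with $|x_\tau|\leq R$.

Let $D\subset X$ be the semi-simplicial set formed by the simplices of $w$ and
their faces. Its shadow is a chain map $\phi\colon C_*(D)\to P$. Through the
Alexander--Whitney map, the chain homotopy $H\phi$ defines a simplicial homotopy
$D\times\Delta^1\to K(P)$ from $\phi$ to $\Phi\phi$. Over a simplex $\tau$, each
of its labels is a sum of boundedly many terms $\pm\phi(\tau')$,
$\pm H\phi(\tau')$ and $\pm\Phi\phi(\tau')$, with $\tau'$ a face of $\tau$. Lift
the homotopy to the covering $X$, starting at the inclusion of $D$. With
$\Pi\colon C_j(D)\to C_{j+1}(X)$ the resulting chain homotopy, we obtain
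\[ w=w_1+\Pi\partial w+\partial\Pi w. \]
By Proposition~\ref{prop:push}, all these chains obey the required bounds on
mass, support and size, and $\Pi\partial w$ lies in $X_{r+L}$. Moreover, $w_1$
lies in $X(F(\Omega))$, and each simplex of $\partial w_1$ is supported in one
of the balls $B(x_\tau,r+L)$.

List the points $x_\tau$ and the points $Rv$, $v\in V$, as $x_1,\dots,x_J$.
Their number is bounded in terms of $b$. By Lemma~\ref{lem:common}, we may apply
Proposition~\ref{prop:compression} to $w_1$, with
\[ U=F(\Omega),\qquad U(j)=F(\Omega\cap B(x_j,r+L)). \]
Each of these balls contains $0$, so $X(U(j))\subset X_{r+L}$. The proposition
follows.
\end{proof}

\subsection{The global deformation}
In what follows, chain maps are defined in degrees $\leq m$ and preserve the
augmentation.

\begin{lem}\label{lem:step}
There is $\eta>0$ such that for all large $r$ there is an equivariant chain map
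\[ \Psi_r\colon C_*(X_{(1+\eta)r})\to C_*(X_{r+(m+1)L}) \]
which is the identity on $C_*(X_r)$. For each simplex $\sigma$, the chain
$\Psi_r\sigma$ has mass at most $C$, and its simplices have size at most
$\exp(Cr)\|\sigma\|$.
\end{lem}

\begin{proof}
Define $\gamma_{-1}=0$ and $\gamma_k=3(\gamma_{k-1}+3)$, and put
$\beta_k=(\gamma_{k-1}+3)\sqrt\eta$. Choose $\eta<1$ so small that
Proposition~\ref{prop:local} applies to $\beta_0,\dots,\beta_m$.

By induction on the dimension, we construct $\Psi=\Psi_r$ together with an
equivariant homotopy $T$, with values in $C_*(X)$, such that
$1-\Psi=\partial T+T\partial$. If $\rad\sigma\leq r$, put $\Psi\sigma=\sigma$
and $T\sigma=0$. For the other $k$-simplices we require that $\Psi\sigma$ lies
in $X_{r+(k+1)L}$. We also require that $\Psi\sigma$ and $T\sigma$ are supported
in $B(c(\sigma),(1+\gamma_k\sqrt\eta)r)$ and obey bounds on mass and size of the
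stated form.

Since $G$ acts freely, it suffices to treat one simplex $\sigma$ in each orbit.
Choose it with $|c(\sigma)|\leq\sqrt n$, and put $w=\sigma-T\partial\sigma$.
Then $\partial w=\Psi\partial\sigma$ lies in $X_{r+kL}$. A face $\tau$ with
$T\tau\neq0$ has radius greater than $r$, so Lemma~\ref{lem:balls} gives
$|c(\tau)-c(\sigma)|\leq2\sqrt\eta\,r$. Hence $w$ is supported in
$B(0,(1+\beta_k)r)$ for large $r$.

Apply Proposition~\ref{prop:local} with $\beta_k$ and $r+kL$, and put
$\Psi\sigma=w'$ and $T\sigma=u$. Then $\partial\Psi\sigma=\Psi\partial\sigma$.
The support condition holds for large $r$, because
$3\beta_k=\gamma_k\sqrt\eta$.
\end{proof}

\begin{thm}\label{thm:shrink}
There are $s_0$ and an equivariant chain map
$\Psi\colon C_*(X)\to C_*(X_{s_0})$ with the following property. If $s\geq2$ and
$\rad\sigma\leq s$, then $|\Psi\sigma|\leq s^C$, and the simplices of
$\Psi\sigma$ have size at most $\exp(Cs)\|\sigma\|$.
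\end{thm}

\begin{proof}
Let $r_0$ be large, and put $r_j=(1+\eta/2)^jr_0$ and $s_0=(1+\eta)r_0$. Then
$r_j+(m+1)L\leq(1+\eta)r_{j-1}$, so the maps $\Psi_{r_j}$ can be composed. Put
\[ \Psi\sigma=\Psi_{r_1}\Psi_{r_2}\cdots\Psi_{r_j}\sigma
\qquad\text{if }\rad\sigma\leq r_j. \]
This does not depend on $j$, since $\Psi_{r_i}\sigma=\sigma$ for $i\geq j$. So
$\Psi$ is a chain map. We may take $j=O(\log s)$, with $r_1+\dots+r_j=O(s)$.
This gives both bounds.
\end{proof}

\section{Isoperimetric inequalities}\label{sec:filling}

\subsection{Simplices of bounded radius}
A simplex of bounded radius involves only a finitely generated subgroup of $A$.
It can therefore be subdivided at polynomial cost.

\begin{prop}\label{prop:subdivide}
There are $d_0$ and an equivariant chain map
$\Theta\colon C_*(X_{s_0})\to C_*(R_{d_0})$ with
$|\Theta\sigma|\leq C\|\sigma\|^m$. If $A$ is torsion, then
$|\Theta\sigma|\leq C$.
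\end{prop}

\begin{proof}
Choose an additive section $\theta\colon I_Q\to M$ of $\partial$. For
$\mu\in M$, let $q(\mu)$ be the lexicographically least point of $\supp z(\mu)$.
Every $G$-orbit in $M$ contains exactly one element $\mu'$ with $q(\mu')=0$ and
$\mu'=\theta\partial\mu'$. Writing $\mu=\kappa(\mu)\cdot\mu'$ defines an
equivariant map $\kappa\colon M\to G$. The element $\kappa(\mu)$ lies over
$q=q(\mu)$, and
\begin{equation}\label{eq:kappa}
\xi(\kappa(\mu))=\mu-[q]\,\theta\big([-q]z(\mu)-[0]\big).
\end{equation}

Let $\sigma\in X_{s_0}$ have size $\ell$ and vertices $\mu_0,\dots,\mu_k$, with
$\kappa(\mu_0)=1$. It is supported in $B(0,2s_0)$. We have
$\mu_0=\theta(z(\mu_0)-[0])$, and $\mu_i-\mu_0$ is the image of an edge label.
By \eqref{eq:kappa}, each $\xi(\kappa(\mu_i))$ is a sum of $O(\ell)$ elements of
a fixed finite subset of $M$. Write $\kappa(\mu_i)=a_it_i$, with $a_i\in A$ and
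with $t_i$ in a fixed finite subset of $G$. Then
$\xi(a_i)=\xi(\kappa(\mu_i))-\xi(t_i)$. Subgroups of finitely generated abelian
groups are finitely generated and undistorted. Hence $a_i$ has length $O(\ell)$
in a fixed finitely generated subgroup of $A$.

Put $\Theta=\kappa$ on vertices. We continue by induction on $k$, defining
$\Theta$ on the simplices $\sigma$ normalized as above and extending it
equivariantly. We require that $\Theta\sigma$ consists of $O(\ell^k)$ simplices
of bounded diameter. We also require that its vertices have the form $at$, where
$a$ has length $O(\ell)$ in a fixed finitely generated subgroup $A_k\subset A$
and $t$ lies in a fixed finite set $T_k$.

The faces of $\sigma$ are translates of normalized simplices by $1$ or by
$a_1t_1$, and $a_1t_1at=a_1(t_1at_1^{-1})t_1t$. So the vertices of the reduced
cycle $\Theta\partial\sigma$ have the required form, for suitable $A_k$ and
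$T_k$. Use a prism to move each vertex $at$ to $a$. The new simplices have
bounded diameter in $G$, hence in $A_k$, because balls in $G$ are finite. Write
$A_k$ as the product of $\Z^c$ and a finite group, and use another prism to
project to $\Z^c$. Then truncate all coordinates to $[-j,j]$, with $j$
decreasing from $O(\ell)$ to $0$. These maps are $1$-Lipschitz, and consecutive
ones are a bounded distance apart. We end with a reduced cycle on a single
vertex, which bounds a chain of no larger mass.

Adding the $O(\ell)$ prisms gives $\Theta\sigma$. If $A$ is torsion, then $c=0$
and the number of prisms is bounded.
\end{proof}

\subsection{Cutting a cycle into small pieces}

\begin{prop}\label{prop:cut}
Fix $1\leq k<m$ and $d\geq1$. Let $z$ be a $k$-cycle of $R_d$ of mass at most
$N$. Then $\iota z$ bounds a chain of $X$ of mass $O(N)$, whose simplices have
radius $O(N^{1/k})$ and size at most $\exp(CN^{1/k})$. The constants may depend
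on $d$.
\end{prop}

\begin{proof}
Take a $\Z^n$-periodic triangulation of $\R^n$. Scale it by a large number $s$
and translate it by a uniformly random element of $\R^n/s\Z^n$. Its barycentric
coordinate functions $b_v$ are $O(1/s)$-Lipschitz. The \emph{color} of $g\in G$
is a vertex $v$ which maximizes $b_v(\bar g)$.

Suppose that the vertices of a simplex $(g_0,\dots,g_k)$ of $z$ have distinct
colors $v_0,\dots,v_k$. Then all the numbers $b_{v_i}(\bar g_0)$ are within
$O(1/s)$ of $\max_vb_v(\bar g_0)\geq1/(n+1)$. In particular they are positive,
so the $v_i$ are vertices of a simplex containing $\bar g_0$. On this simplex,
the $k$ affine functions $b_{v_i}-b_{v_0}$ have independent linear parts. The
event therefore has probability $O(s^{-k})$. Take $s=CN^{1/k}$ with $C$ large.
Then there is a translate for which every simplex of $z$ has at most $k$ colors.

Join two vertices if they have the same color and belong to a common simplex of
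$z$. Choose a vertex in each component of this graph, and let $f$ send each
vertex to the chosen vertex of its component. Every tuple of $f(z)$ then has a
repeated entry. Fix a total order on $G$. The chain map which sorts a tuple,
with sign, and kills tuples with repetitions is homotopic to the identity. By
acyclic models, the homotopy can be chosen to use only the entries of the given
tuple and to depend only on their order pattern. Hence $f(z)$ bounds a chain of
mass $O(N)$. Adding the prism between $z$ and $f(z)$, we obtain $z=\partial w$
in $EG$ with $|w|=O(N)$. Each simplex of $w$ has its vertices in
$\sigma\cup f(\sigma)$ for some simplex $\sigma$ of $z$.

Thus two vertices $g,h$ of a simplex of $w$ are joined by $O(N)$ steps of length
at most $d$, whose images in $Q$ stay within $O(s)$ of $\bar g$. Since
$\xi(g't)-\xi(g')=\bar g'\xi(t)$, the difference $\xi(h)-\xi(g)$ has a lift to
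$P_1$ of norm $O(N)$ which is supported in $B(\bar g,Cs)$.

We now lift the simplices of $w$ and their faces to $X$, by induction on the
dimension. For those in $R_d$ we use $\iota$. For the remaining edges we use the
labels just found. For the remaining simplices we choose the top label by
Lemma~\ref{lem:division}. After at most $m$ stages, all radii are $O(s)$ and all
sizes are at most $N\exp(Cs)$. The lift of $w$ has boundary $\iota z$.
\end{proof}

\subsection{The upper bounds}

\begin{thm}\label{thm:main}
Let $m\geq2$ and suppose that $A$ is $m$-tame. Then $G$ is of type $F_m$, and
\[ \FV_G^{k+1}(N)\preccurlyeq\exp(N^{1/k})\qquad(1\leq k<m). \]
If $A$ is a torsion group, then these functions are polynomially bounded. The
same bounds hold for $\delta^k_G$ when $2\leq k<m$.
\end{thm}

\begin{proof}
Let $z$ be a $k$-cycle of $R_d$ of mass at most $N$, and let $w$ be the filling
of $\iota z$ from Proposition~\ref{prop:cut}. By Theorem~\ref{thm:shrink}, the
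chain $\Psi w$ has mass at most $CN^C$, and its simplices have size at most
$\exp(CN^{1/k})$. By Proposition~\ref{prop:subdivide}, the chain $\Theta\Psi w$
of $R_{d_0}$ has mass at most $\exp(CN^{1/k})$, and at most $CN^C$ if $A$ is
torsion. Its boundary is $\Theta\Psi\iota z$.

Since $C_*(EG)$ is a free resolution of $\Z$, there is an equivariant homotopy
$T$ between the identity and $\Theta\Psi\iota$. Hence
\[ z=\partial(\Theta\Psi w+Tz). \]
There are finitely many orbits of $k$-simplices in $R_d$. So $Tz$ has mass
$O(N)$ and lies in $R_{d'}$, for some $d'$ depending only on $d$.
Lemma~\ref{lem:rips} now gives type $FP_m$ and the bounds for $\FV_G^{k+1}$.

As $A$ is $2$-tame, $G$ is finitely presented by \cite{BS}. It is therefore of
type $F_m$. The last assertion follows from
$\delta_G^k\preccurlyeq\FV_G^{k+1}$.
\end{proof}

\begin{cor}\label{cor:FP}
Let $k\geq1$ and let $G$ be a metabelian group of type $FP_{k+1}$.
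\begin{enumerate}
\item If $G=A\rtimes Q$, or if $G$ has finite Pr\"ufer rank, then
$\FV_G^{k+1}(N)\preccurlyeq\exp(N^{1/k})$.
\item If the commutator subgroup of $G$ is torsion, then $\FV_G^{k+1}$ is
polynomially bounded.
\end{enumerate}
\end{cor}

\begin{proof}
Type $FP_m$ implies that $A$ is $m$-tame when $G$ has finite Pr\"ufer rank, by
\AA berg \cite{Ab}. It also does so when the extension splits or $A$ is torsion,
by Kochloukova \cite{Ko}; see also Noskov \cite{No}. Apply
Theorem~\ref{thm:main} with $m=k+1$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Sharpness of the exponent}
The lower bound below uses the familiar spheres in the solvable Lie groups
$\mathrm{Sol}_{2k+1}$; compare \cite{Gr93,Yo}, and \cite[Chapter~10]{Ep} and
\cite{LY} for arithmetic groups. We include the short calculation in order to
match it with the upper bound.

\begin{thm}\label{thm:sharp}
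For every $k\geq1$ there is a polycyclic metabelian group $G$ with
$\FV_G^{k+1}(N)\simeq\exp(N^{1/k})$.
\end{thm}

\begin{proof}
Let $A$ be the ring of integers of a totally real field of degree $k+1$, let $Q$
be its group of totally positive units, and put $G=A\rtimes Q$. Since $A$ is
finitely generated over $\Z$, the set $\Sigma$ is empty. So
Theorem~\ref{thm:main} gives the upper bound.

By Dirichlet's unit theorem, $G$ acts freely, properly, cocompactly and
isometrically on
\[ S=\Big\{(x,t)\in\R^{k+1}\times\R^{k+1}\ \Big|\ \sum t_i=0\Big\},\qquad
ds^2=\sum_i\big(dt_i^2+e^{-2t_i}dx_i^2\big). \]
By the Federer--Fleming deformation theorem \cite[\S10.3]{Ep}, we may compute
$\FV_G^{k+1}$ with Lipschitz chains in $S$.

Let $\pi\colon\R\to[0,1]$ be the nearest point projection. For $T\geq1$ consider
the convex polytope
\[ D=\Big\{u\in\R^{k+1}\ \Big|\ \sum|u_i-\pi(u_i)|\leq(k+1)T\Big\}. \]
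The formulas $x_i=e^T\pi(u_i)$ and $t_i=T-|u_i-\pi(u_i)|$ define a map
$\partial D\to S$ which does not increase the lengths of curves. It is a
$k$-cycle of volume $O(T^k)$.

The form $dx_1\wedge\dots\wedge dx_{k+1}$ is exact on $S$, and has norm one
because $\sum t_i=0$. By Stokes' theorem, its integral over any filling equals
the integral of its pullback to $D$ under $u\mapsto(e^T\pi(u_i))_i$. This is
$e^{(k+1)T}$, which proves the lower bound.
\end{proof}

\subsection{Modules of large Krull dimension}

\begin{eg}
Let $1\leq c\leq n$. Over a sufficiently large finite field $\mathbb F$, choose
affine linear forms $l_1,\dots,l_n$ in $c$ variables whose zero sets, together
with the hyperplane at infinity, are in general position. Put
\[ A=\mathbb F[x_1,\dots,x_c,l_1^{-1},\dots,l_n^{-1}],\qquad G=A\rtimes\Z^n, \]
where the generators of $\Z^n$ act by multiplication by the $l_i$.

Let $e_1,\dots,e_n$ be the standard basis of $\R^n$ and put
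$e_0=-e_1-\dots-e_n$. The tropicalization of $\operatorname{Spec}A$ is the union
of the cones spanned by $c$ of the vectors $e_0,\dots,e_n$. By \cite{BG84}, its
set of directions is $\Sigma$ up to sign. A vanishing positive combination of
the $e_i$ must involve all $n+1$ of them. So $A$ is $m$-tame whenever
$mc\leq n$. By Theorem~\ref{thm:main}, the function $\FV_G^{k+1}$ is
polynomially bounded for $2\leq k+1\leq n/c$. Here the Krull dimension $c$ and
the dimension $k$ may both be arbitrarily large. Our method does not determine
the optimal polynomial degree.
\end{eg}

\appendix
\section{List of symbols}

{\small
\begin{tabular}{rll}
$|w|$ & Mass of a chain. & \S\ref{sec:prelim}\\
$EG$, $R_d$ & Tuples in $G$; those of diameter at most $d$. & \S\ref{sec:prelim}\\
$\Sigma$ & Directions which are not contracting. & \S\ref{sec:prelim}\\
$M$, $\xi$ & The module $I_G/I_AI_G$ and the derivation $G\to M$. & \S\ref{sec:labels}\\
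$E$, $F$, $P$ & Cubical chains; a resolution of $A$; their extension. & \S\ref{sec:labels}\\
$K(U)$ & Dold--Kan construction. & \S\ref{sec:labels}\\
$X$, $X_r$ & Labelled simplices; those of radius at most $r$. & \S\ref{sec:labels}\\
$\|\sigma\|$, $c(\sigma)$ & Size and center of a labelled simplex. & \S\ref{sec:labels}\\
$\Psi$ & Chain map which reduces the radius. & \S\ref{sec:shrinking}\\
$\Theta$ & Chain map from $X_{s_0}$ to $R_{d_0}$. & \S\ref{sec:filling}
\end{tabular}}

\end{document}
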